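# Fast rotation prevents blow-up of Navier–Stokes flow in an ellipsoid with no-slip walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional Navier–Stokes equations in a rotating ball or ellipsoid, with the no-slip boundary condition, are globally regular for arbitrarily large smooth data once the rotation is fast enough. No symmetry or preparation of the data is assumed, and the required speed is polynomial in their size. For fluid starting from rest under a large force, we prove the same in every smooth bounded container. The main tool is a dispersive estimate for the Stokes–Coriolis resolvent, valid in all such containers and sharp up to a logarithm.

## 1. Introduction

Let $D\subset\mathbb R^3$ be a bounded domain with smooth boundary. We consider

$$
\begin{cases}
\partial_tu-\Delta u+\Omega\, e_3\times u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0,\\
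u|_{\partial D}=0,\qquad u(0)=u_0 .
\end{cases}\tag{NS}
$$

The question is whether, for given large data, the solution is globally regular when $|\Omega|$ is large.

### Previous results

Without no-slip walls the answer is yes. This is due to Babin, Mahalov and Nicolaenko [2] in periodic boxes, to Chemin, Desjardins, Gallagher and Grenier [5] in $\mathbb R^3$ (see also Iwabuchi and Takada [15]), and to Gallay and Roussier-Michon [11] in $\mathbb R^2\times\mathbb T$. Flat stress-free walls reduce to these cases by reflection. Fujii and Watanabe [10] treat compressible flow in $\mathbb R^3$. The authors of [11] point out that vertical periodicity "has no physical justification", and that boundary conditions "will have to be considered ultimately".

For no-slip walls there is an asymptotic theory of Ekman layers, in which the viscosity vanishes as the rotation grows. It covers flat plates [5, 12, 18], certain topographies [6], and a ball under a smallness assumption near the equator [20], where the layer degenerates [19]. To my knowledge, regularization of general large data by fast rotation was not known for any bounded no-slip container in $\mathbb R^3$, including the ball.

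There are two obstacles. Waves cannot escape to infinity. Also, the Coriolis and Stokes operators do not commute, so the $\Omega$-uniform Sobolev estimates used in the boundaryless proofs are unavailable.

### New results

Let $H$ and $V$ be the closures of the divergence-free fields of $C_c^\infty(D)$ in $L^2$ and in $H^1_0$. We allow forces
$$f=\operatorname{Re}(e^{i\omega t}f_0),\qquad f_0\in W^{1,1}(0,\infty;L^2(D)).$$
The frequency $\omega\in\mathbb R$ is arbitrary and may depend on $\Omega$, so resonant forcing is included.

Call (NS) *globally regular* if it has a Leray–Hopf solution in $L^8_{\rm loc}([0,\infty);L^4(D))$. By the Serrin theory [21, Ch. V], this is then the only Leray–Hopf solution. It is strong for $t>0$, and up to $t=0$ if $u_0\in V$. It is smooth on $(0,\infty)\times\overline D$ if $f$ is. The bounded skew-symmetric Coriolis term does not affect these facts.

**Theorem 1.** Let $D$ be an ellipsoid, with arbitrary semi-axes and orientation. Let $s>7/2$ and $\alpha<1/4$. There are $\sigma=\sigma(s)>0$ and $\Omega_0=\Omega_0(D,s,\alpha)$ such that (NS) is globally regular whenever $|\Omega|\ge\Omega_0$, $u_0\in H\cap H^s(D)$, and
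$$\|u_0\|_{H^s}\le|\Omega|^\sigma,\qquad \|f_0\|_{W^{1,1}L^2}\le|\Omega|^\alpha .$$

The datum need only be tangent to the wall. Impulsive spin-up of a ball, with $u_0=a\times x$, is therefore included.

**Theorem 2.** Let $D$ be any smooth bounded domain, $u_0=0$ and $\alpha<1/4$. Then (NS) is globally regular whenever $|\Omega|\ge\Omega_0(D,\alpha)$ and $\|f_0\|_{W^{1,1}L^2}\le|\Omega|^\alpha$.

Write $Jv=e_3\times v$, and define $A:V\to V'$ and its resolvent by
$$\langle Au,v\rangle=\langle\nabla u,\nabla v\rangle+\Omega\langle Ju,v\rangle,\qquad R(\tau)=(i\tau+A)^{-1}.$$

**Theorem 3.** In any smooth bounded domain, for large $|\Omega|$ and all $\tau\in\mathbb R$,
$$\|R(\tau)g\|_{L^4}\le C_D\,(|\Omega|+|\tau|)^{-1/8}\log|\Omega|\;\|g\|_{V'} .$$

The case of large initial data in containers other than ellipsoids is not settled here.

### Method

We transplant the strategy that Angulo-Castillo and Ferreira [1], following [8, 16], use for the rotating Euler equations in $\mathbb R^3$. The Coriolis term drops out of suitable energy estimates, dispersion gains a negative power of $\Omega$ in a norm that controls blow-up, and this gain closes the nonlinear argument.

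In a container we obtain the gain one time frequency at a time, from the helicity flux through horizontal planes. (Stationary dispersive estimates in $\mathbb R^3$ appear in [17].) In an ellipsoid, the Littlewood–Paley energy estimates of [1] are replaced by an estimate built on the Legendre operator. Colin de Verdière and Vidal [7] showed that this operator commutes with the inviscid Coriolis operator.

## 2. Notation

By a reflection we may assume $\Omega>0$. Throughout, $\Omega$ is large and
$$h=\Omega^{-1/2},\qquad \ell=\log\Omega,\qquad \lambda=\tau/\Omega .$$
Implicit constants depend only on $D$ and on fixed exponents. In linear estimates fields are complex. The $L^2$ norm is $\|\cdot\|$, and $\|v\|_V=\|\nabla v\|$.

For $u=R(\tau)g$ we have
$$\|\nabla u\|^2=\operatorname{Re}\langle g,u\rangle,\qquad\text{hence}\qquad\|\nabla u\|\le\|g\|_{V'}.\tag{2.1}$$

Functions on $D$ are extended by zero. Put $\nabla'=(\partial_1,\partial_2)$ and
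$$[v]=\operatorname*{ess\,sup}_{z}\|v(\cdot,\cdot,z)\|_{L^2(\mathbb R^2)} .$$
For $v\in H^1(\mathbb R^3)$,
$$[v]^2\lesssim\|v\|\|\nabla v\|,\qquad \|v\|_4\lesssim\|v\|^{1/4}\|\nabla v\|^{3/4}.\tag{2.2}$$
The first inequality also holds for $v\in H^1(D)$, with $\|v\|_{H^1(D)}$ in place of $\|\nabla v\|$. Ladyzhenskaya's inequality on each horizontal plane gives
$$\|v\|_4^2\lesssim\min\big([v]\,\|\nabla'v\|,\ \|v\|\,[\nabla'v]\big).\tag{2.3}$$
On the layer $D_\delta=\{x\in D:\operatorname{dist}(x,\partial D)<\delta\}$, the Hardy and trace inequalities give
$$\|v\|_{L^2(D_\delta)}\lesssim\delta\|\nabla v\|\quad(v\in H^1_0),\qquad 
\|v\|_{L^2(D_\delta)}\lesssim\delta^{1/2}\|v\|_{H^1}\quad(v\in H^1(D)).\tag{2.4}$$
We use the orthonormal components $v_\pm=(v_1\mp iv_2)/\sqrt2$ and $v_3$.

## 3. Dispersion in an arbitrary container

For $\lambda\ge0$ set
$$\mathcal N_\lambda(u)=[u_-]+[u_3]+|1-\lambda|^{1/2}[u_+].$$

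**Lemma 4.** Let $0\le\lambda\le1+h$ and $u=R(\tau)(g+F)$, where $g\in V'$ and $F\in H^1(D)$. Then
$$\mathcal N_\lambda(u)\lesssim h^{1/2}X,\qquad X:=\|\nabla u\|+\|g\|_{V'}+h\|\operatorname{curl}F\| .$$

*Proof.* **Step 1: two identities.** Let $\mathcal K=\partial_3-i\lambda\operatorname{curl}$. Test the resolvent equation with $\operatorname{curl}\Phi$, where $\Phi\in C_c^\infty(D)$. Since $\operatorname{curl}Ju=-\partial_3u$, we get
$$|\langle\mathcal Ku,\Phi\rangle|\lesssim h^2X\|\nabla^2\Phi\|+hX\|\Phi\|.\tag{3.1}$$
Pointwise,
$$2\operatorname{Re}(\bar u\cdot\mathcal Ku)=\partial_3|u|^2-\lambda\operatorname{div}(iu\times\bar u),\qquad (iu\times\bar u)_3=|u_+|^2-|u_-|^2 .$$
As $u\in H_0^1$, for smooth real $\zeta=\zeta(x_3)$ this gives
$$-2\operatorname{Re}\langle\mathcal Ku,\zeta u\rangle=\int\zeta'\big((1-\lambda)|u_+|^2+(1+\lambda)|u_-|^2+|u_3|^2\big).\tag{3.2}$$

Put $\epsilon=\max(1-\lambda,h)\le1$, so that $|1-\lambda|\le\epsilon\le1-\lambda+2h$. Define
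$$e(z)=\int_{x_3=z}\big(\epsilon|u_+|^2+|u_-|^2+|u_3|^2\big),\qquad M^2=\sup e,\qquad Y=M+h^{1/2}X .$$
We have $M\le[u]\lesssim X$ by (2.2), and we must show $M\lesssim h^{1/2}X$.

Fix $z_0$. Let $\zeta_b=\zeta((x_3-z_0)/b)$, where $\zeta$ is smooth and nondecreasing, equals $0$ on $(-\infty,0]$, and equals $1$ on $[1,\infty)$. For $|z-z_0|\le h$ we have $|\sqrt{e(z)}-\sqrt{e(z_0)}|\le h^{1/2}X$. Hence (3.2) implies
$$e(z_0)\lesssim|\langle\mathcal Ku,\zeta_hu\rangle|+hX^2 .$$
It therefore suffices to prove
$$|\langle\mathcal Ku,\zeta_hu\rangle|\lesssim h^{1/2}XY,\tag{3.3}$$
since this gives $M^2\lesssim h^{1/2}XM+hX^2$.

**Step 2: a test function.** The component $u_+$ is poorly controlled when $\lambda$ is near $1$. We therefore cut off its larger scales more gradually.

For $r>0$ let $v^r=\eta_r*(\chi_ru)\in C_c^\infty(D)$. Here $\eta_r$ is a standard mollifier of radius $r$. The cutoff $\chi_r$ takes values in $[0,1]$, vanishes on $D_{2r}$, equals $1$ on $D\setminus D_{3r}$, and satisfies $|\nabla\chi_r|\le1/r$. By (2.4),
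$$\|u-v^r\|\lesssim rX,\qquad\|\nabla v^r\|\lesssim X,\qquad\|\nabla^2v^r\|\lesssim X/r .$$
Also $[v^r_\bullet]\le[u_\bullet]$ for each component $\bullet\in\{+,-,3\}$.

Let $N\ge0$ be the least integer with $2^N\epsilon\ge1$. Set $r_j=2^jh$, $b_j=2^{2j/5}h$, and
$$a_j=v_+^{r_j}-v_+^{r_{j+1}}\quad(0\le j<N),\qquad a_N=v_+^{r_N}.$$
Then $\sum_ja_j=v^h_+$, and
$$\|\nabla a_j\|\lesssim X,\quad\|\nabla^2a_j\|\lesssim X/r_j,\quad[\nabla a_j]\lesssim r_j^{-1/2}X,\quad[a_j]\lesssim2^{j/2}Y .$$
The last bound follows from (2.2) if $j<N$, and from $[u_+]\le\epsilon^{-1/2}M$ if $j=N$. Define
$$\Phi_-=\zeta_hv_-^h,\qquad\Phi_3=\zeta_hv_3^h,\qquad\Phi_+=\sum_{j=0}^N\zeta_{b_j}a_j .$$

**Step 3: estimates.** In general,
$$\|\nabla^2(\zeta_ba)\|\lesssim\|\nabla^2a\|+b^{-1}\|\nabla a\|+b^{-3/2}[a].$$
This gives $\|\nabla^2(\zeta_{b_j}a_j)\|\lesssim2^{-j/10}h^{-3/2}Y$. Since $[v_-^h],[v_3^h]\le M$, it follows that $\|\nabla^2\Phi\|\lesssim h^{-3/2}Y$.

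The function $\beta_j=\zeta_{b_j}-\zeta_h$ is bounded by $1$ and supported in a slab of thickness $b_j\lesssim1$. Thus $\|\Phi\|\lesssim\|u\|+\sum_jb_j^{1/2}[u]\lesssim X$. By (3.1),
$$|\langle\mathcal Ku,\Phi\rangle|\lesssim h^{1/2}XY .$$

It remains to replace $\Phi$ by $\zeta_hu$. First, $|\langle\mathcal Ku,\zeta_h(u-v^h)\rangle|\lesssim hX^2$. Second, $\Phi-\zeta_hv^h$ has only a $+$ component, namely $\sum_j\beta_ja_j$, and
$$(\mathcal Ku)_+=(1-\lambda)\partial_3u_++\tfrac{\lambda}{\sqrt2}(\partial_1-i\partial_2)u_3 .$$
Integrate the horizontal derivatives by parts and use $\epsilon\le2^{1-j}$. This yields
$$|\langle(\mathcal Ku)_+,\beta_ja_j\rangle|\lesssim\epsilon Xb_j^{1/2}[a_j]+b_jM[\nabla a_j]\lesssim\big(2^{-3j/10}+2^{-j/10}\big)h^{1/2}XY .$$
Summing in $j$ proves (3.3). ∎

**Lemma 5.** If $u\in V$, $\|\nabla u\|\le X$ and $[u_-]+[u_3]\lesssim h^{1/2}X$, then $\|u\|_4\lesssim h^{1/4}\ell X$.

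*Proof.* Let $\mathcal S$ be the Fourier multiplier $(\xi_1-i\xi_2)/(\xi_1+i\xi_2)$, which is unitary on each horizontal plane. By (2.3), the functions $u_3$, $u_-$ and $\mathcal Su_-$ have $L^4$ norm $\lesssim h^{1/4}X$.

It remains to bound $w=u_++\mathcal Su_-$. The condition $\operatorname{div}u=0$ reads
$$(\partial_1+i\partial_2)w=-\sqrt2\,\partial_3u_3 .$$
Let $\Pi_k$, $k=1,2,4,\dots$, be an inhomogeneous Littlewood–Paley decomposition in $x_3$. Then
$$\|\Pi_kw\|\lesssim X/k,\qquad[\nabla'\Pi_kw]\lesssim k[u_3]\lesssim kh^{1/2}X .$$
So $\|\Pi_kw\|_4\lesssim h^{1/4}X$ by (2.3). There are $O(\ell)$ blocks with $k\le1/h$. The sum of the other blocks has $L^2$ norm $\lesssim hX$ and gradient norm $\lesssim X$. By (2.2), its $L^4$ norm is $\lesssim h^{1/4}X$. ∎

**Proof of Theorem 3.** By complex conjugation assume $\tau\ge0$. Let $u=R(\tau)g$. The imaginary part of the energy identity is
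$$(\lambda-1)\|u_+\|^2+(\lambda+1)\|u_-\|^2+\lambda\|u_3\|^2=h^2\operatorname{Im}\langle g,u\rangle\le h^2\|g\|_{V'}^2.\tag{3.4}$$
For any fixed $C_0\ge2$ we deduce
$$\mathcal N_\lambda(R(\tau)g)\lesssim h^{1/2}\|g\|_{V'}\qquad(0\le\lambda\le C_0).\tag{3.5}$$
Indeed, this is Lemma 4 when $\lambda\le1$, and it follows from (3.4) and (2.2) when $\lambda\ge1$. Lemma 5 now proves the theorem for $\lambda\le2$. For $\lambda\ge2$, (3.4) gives $\tau\|u\|^2\le2\|g\|_{V'}^2$, and (2.2) finishes the proof. ∎

*The exponent $1/8$ is optimal.* Take $u=v((x-x_0)/h)$, with $v$ a fixed nonzero divergence-free test field and $x_0\in D$. Then $\|u\|_4\sim h^{3/4}$, while $\|Au\|_{V'}\lesssim\|\nabla u\|+\Omega\|u\|_{6/5}\lesssim h^{1/2}$.

## 4. The nonlinear argument

Fix $8<q<\infty$, and let $q'$ be the conjugate exponent. In this section a hat denotes the Fourier transform in time. Let $\mathcal Y$ be the space of real fields $u\in L^q(\mathbb R;L^4(D))$ that vanish for $t<0$ and satisfy
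$$\|u\|_{\mathcal Y}:=\|\hat u\|_{L^{q'}(\mathbb R;L^4)}<\infty .$$
Since $q'\le4\le q$, the Hausdorff–Young and Minkowski inequalities give $\|u\|_{L^qL^4}\lesssim\|u\|_{\mathcal Y}$. In particular $\mathcal Y$ is complete.

Let $U$ be the solution of the linear problem with data $u_0$ and $f$. Extending $U$ and $f$ by zero to $t<0$, we have $\hat U(\tau)=R(\tau)(u_0+\hat f(\tau))$.

**Proposition 6.** There is $c=c(D,q)>0$ such that (NS) is globally regular if
$$\|U\|_{\mathcal Y}\le c\,\Omega^{1/8-1/q}/\ell .$$

*Proof.* Set
$$B(u,v)(t)=-\int_{-\infty}^te^{-(t-t')A}\operatorname{div}(u\otimes v)(t')\,dt' .$$
The operator $A$ comes from a coercive form, so its semigroup is analytic and exponentially stable, and
$$\|e^{-tA}\operatorname{div}\|_{L^2\to L^2}\le C_\Omega t^{-1/2}e^{-c't}.$$
This kernel is integrable, and its Fourier transform is $R(\tau)\operatorname{div}$. Hence $B(u,v)$ vanishes for $t<0$ and has transform $-R(\tau)\operatorname{div}\widehat{u\otimes v}$.

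By Young's inequality,
$$\|\widehat{u\otimes v}\|_{L^rL^2}\lesssim\|u\|_{\mathcal Y}\|v\|_{\mathcal Y},\qquad 1/r=1-2/q .$$
By Theorem 3 and $q>8$, the function $\tau\mapsto\|R(\tau)\operatorname{div}\|_{L^2\to L^4}$ has $L^q$ norm $\lesssim\Omega^{-1/8+1/q}\ell$. As $1/q'=1/r+1/q$, Hölder's inequality yields
$$\|B(u,v)\|_{\mathcal Y}\lesssim\Omega^{-1/8+1/q}\ell\,\|u\|_{\mathcal Y}\|v\|_{\mathcal Y}.$$
For small $c$, the contraction principle gives $u\in\mathcal Y$ with $u=U+B(u,u)$.

On bounded time intervals, $u\in L^8L^4$ and $\operatorname{div}(u\otimes u)\in L^2V'$. Linear variational theory then gives $u\in C_tH\cap L^2_tV$, with the energy equality. So $u$ is a Leray–Hopf solution in the required class. ∎

**Proof of Theorem 2.** Integration by parts gives $\|\hat f_0(\tau)\|\lesssim(1+|\tau|)^{-1}\|f_0\|_{W^{1,1}L^2}$. By Theorem 3, uniformly in $\omega$,
$$\|R(\tau)\hat f(\tau)\|_{L^{q'}L^4}\lesssim\Omega^{-1/8+\alpha}\ell.\tag{4.1}$$
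Choose $q$ with $1/q<1/4-\alpha$ and apply Proposition 6. ∎

For Theorem 1 we must bound $R(\tau)u_0$ in $L^{q'}L^4$ by a power of $\Omega$ strictly below $1/8$. This occupies the rest of the paper.

## 5. Inertial modes of an ellipsoid

After a translation, write $D=\{Ty:|y|<1\}$ with $T$ linear. Composing $T$ with an orthogonal map, we arrange that $x_3$ is a constant multiple of $y_3$. Horizontal planes are then the same in both coordinate systems. Put
$$\rho=1-|y|^2,\quad\Gamma=TT^{\mathsf t},\quad Z_i=(e_i\times y)\cdot\nabla_y,\quad E=y\cdot\nabla_y=x\cdot\nabla_x .$$
The fields $Z_i$ are linear, divergence-free and tangent to the level sets of $\rho$. Away from the origin they span the tangent planes of these sets. The Legendre operator is
$$L=-\operatorname{div}(\rho\Gamma\nabla)-\sum_iZ_i^2=-\Delta_y+E^2+3E.\tag{5.1}$$
All these operators act componentwise.

We use the following facts from [7, §§2–3]; see also [3, 14].

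* $L$ is symmetric on $C^\infty(\overline D)$. It equals $n(n+3)$ on the space $\mathcal E_n$ of polynomials of degree $n$ that are orthogonal in $L^2(D)$ to all polynomials of lower degree.
* The Leray projection $\mathbb P$ preserves polynomial fields of degree at most $n$.

Since $\mathbb P$ is self-adjoint, it preserves each $\mathcal E_n^3$. Thus $H=\bigoplus_{n\ge1}(H\cap\mathcal E_n^3)$, and the skew-adjoint operator $\mathbb PJ$ preserves each summand. So $H$ has an orthonormal basis of *modes* $\varphi_j$ with
$$\varphi_j\in\mathcal E_{n_j}^3,\qquad\mathbb PJ\varphi_j=-i\lambda_j\varphi_j,\qquad\lambda_j\in[-1,1].$$
There are $O(N^3)$ modes with $n_j\le N$.

We need two classical facts about polynomials. The first is Markov's inequality
$$\|\varphi_j\|_{H^1(D)}\lesssim n_j^2 .$$
It follows from the one-dimensional $L^2$ Markov inequality [13] by integrating over all chords of the unit ball of length at least $1$.

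The second is that the $L^2$ distance from $v\in H^s(D)$ to the polynomials of degree at most $N$ is $\lesssim N^{-s}\|v\|_{H^s}$. To see this, extend $v$ to a cube and apply [4]. If $u_0=\sum c_j\varphi_j$ and $s>7/2$, Cauchy–Schwarz on dyadic blocks therefore gives
$$\sum_{n_j\ge N}n_j^2|c_j|\lesssim N^{7/2-s}\|u_0\|_{H^s}\qquad(N\ge1).\tag{5.2}$$

Until the summation in Section 7, fix one mode $\varphi$, of degree $n$ and with $\mathbb PJ\varphi=-i\lambda_*\varphi$. Put $m=n^2$ and $\tau_*=\Omega\lambda_*$. Constants are independent of the mode.

**Lemma 7.** (a) For $0<\delta<1/4$ there is $\varphi^\delta\in V$, equal to $\varphi$ outside $D_{C\delta}$, with
$$\|\varphi-\varphi^\delta\|\lesssim\delta^{1/2}m,\qquad\|\nabla\varphi^\delta\|\lesssim\delta^{-1/2}m,\qquad[\varphi^\delta]\lesssim m .$$
(b) $1-|\lambda_*|\gtrsim n^{-12}$.

*Proof.* (a) We use a Hopf-type cutoff. The field $\psi(y)=T^{-1}\varphi(Ty)$ is divergence-free and tangent to the unit sphere. In polar coordinates let
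$$W(r\theta)=r^{-1}\int_r^1r'\,\psi_{\rm tan}(r'\theta)\,dr' .$$
Then $W$ has no radial component, and $\operatorname{div}W=\psi_{\rm rad}$.

Take a standard cutoff $\chi(r)$ equal to $1$ for $r\le1-2\delta$ and to $0$ for $r\ge1-\delta$. The field $\chi\psi-\chi'W$ is divergence-free. Let $\varphi^\delta$ be its push-forward by $T$. On $\{r>1-2\delta\}$, (2.4) shows that the $L^2$ norms of $\psi$, $W/\delta$ and $\nabla W$ are $\lesssim\delta^{1/2}m$. This gives the first two bounds. The third follows from (2.2), applied to $\varphi$ and to $\varphi-\varphi^\delta$ in $H^1(D)$.

(b) Let $\phi$ be the unitary spatial Fourier transform of the zero extension of $\varphi$. Then $\|\phi\|=1$, $|\phi|\lesssim1$ and $\xi\cdot\phi=0$. So $\phi\times\bar\phi$ is parallel to $\xi$, and
$$1-|\lambda_*|=1-|\langle J\varphi,\varphi\rangle|\ge\int\Big(1-\frac{|\xi_3|}{|\xi|}\Big)|\phi|^2\,d\xi .$$
Part (a) with $\delta=1/K$ gives $\int_{|\xi|>K}|\phi|^2\lesssim m^2/K$. This is at most $1/4$ for $K=Cm^2$ with $C$ large. The set $\{|\xi|\le K,\ 1-|\xi_3|/|\xi|\le a\}$ has volume $O(aK^3)$, so it carries mass at most $1/4$ for $a=cK^{-3}$ with $c$ small. Hence $1-|\lambda_*|\ge a/2\gtrsim m^{-6}$. ∎

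## 6. The viscous response to one mode

Fix $C_0\ge2$; it will be chosen in Section 7, depending only on $D$. For $\tau\in I=[0,C_0\Omega]$ put
$$u=R(\tau)\varphi,\qquad X=X(\tau)=\|\nabla u\|+\frac{mh^{-1/2}}{|\tau-\tau_*|+h^{-1}} .$$
Since $|\tau-\tau_*|\lesssim h^{-2}$, we have
$$m\lesssim h^{-3/2}X.\tag{6.1}$$

**Lemma 8.** On $I$,
$$\mathcal N_\lambda(u)\lesssim h^{1/2}X,\qquad\|u\|_4\lesssim h^{1/4}\ell X,\qquad X\lesssim\frac{mh^{-1/2}}{|\tau-\tau_*|}.$$
Moreover $\|X\|_{L^{q'}(I)}\lesssim mh^{-1/2}$.

*Proof.* Let $g=-\Delta\varphi^h+(i\tau+\Omega J)(\varphi^h-\varphi)$. By Lemma 7 and (2.4),
$$\|g\|_{V'}\lesssim\|\nabla\varphi^h\|+\Omega h\|\varphi^h-\varphi\|\lesssim mh^{-1/2}.$$
In $V'$ we have $(i\tau+A)\varphi^h=i(\tau-\tau_*)\varphi+g$. Therefore
$$i(\tau-\tau_*)u=\varphi^h-R(\tau)g.\tag{6.2}$$
This proves the pointwise bound on $X$.

If $|\tau-\tau_*|\ge1/h$, then (6.2), (3.5) and Lemma 7 give
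$$\mathcal N_\lambda(u)\lesssim m/|\tau-\tau_*|\lesssim h^{1/2}X .$$
If $|\tau-\tau_*|\le1/h$, then $\lambda\le1+h$ and $h\|\operatorname{curl}\varphi\|\lesssim X$. Lemma 4, with the single source $F=\varphi$, gives $\mathcal N_\lambda(u)\lesssim h^{1/2}X$ again. The $L^4$ bound follows from Lemma 5.

Finally, Plancherel's theorem and the energy identity give
$$\int_{\mathbb R}\|\nabla R(\tau)\varphi\|^2d\tau=2\pi\int_0^\infty\|\nabla e^{-tA}\varphi\|^2dt=\pi .$$
To bound $\|X\|_{L^{q'}(I)}$, use this identity and Hölder's inequality on $|\tau-\tau_*|\le1/h$. Elsewhere use the pointwise bound and $q'>1$. ∎

Lemma 8 gives exactly the borderline power $h^{-1/4}=\Omega^{1/8}$. The next two lemmas improve on it. The layer thickness $h^{4/5}$ used below is Stewartson's scale for degenerate Ekman layers (see [19]).

**Lemma 9.** If $n\le h^{-2/5}$, then
$$\sum_i\|\nabla Z_iu\|+\|\nabla^2u\|_{L^2(|y|<3/4)}\lesssim h^{-2/5}X .$$

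*Proof.* We have
$$(i\tau+\Omega J)u-\Delta u+\nabla p=\varphi.\tag{6.3}$$
By stationary Stokes regularity [21, Ch. III], $u$ and $p$ are smooth on $\overline D$, and
$$\|u\|_{H^3}\lesssim\|\varphi-(i\tau+\Omega J)u\|_{H^1}\lesssim h^{-2}X .$$
Interpolation gives $\|u\|_{H^2}\lesssim X/h$.

Let $\delta=h^{4/5}$ and $b=\rho\,\chi(\rho/\delta)$. Here $\chi$ is smooth with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $a=\rho-b\ge0$ is compactly supported in $D$, and $|\Delta a|\lesssim1/\delta$. Define
$$L_\delta=-\operatorname{div}(a\Gamma\nabla)-\sum_iZ_i^2=L+\operatorname{div}(b\Gamma\nabla),\qquad G^2=\sum_i\|\nabla Z_iu\|^2 .$$
We pair (6.3) with $L_\delta u$ and take real parts. Repeated indices are summed.

*Rotation.* The operator $L_\delta$ is real, scalar and symmetric, and $i\tau+\Omega J$ is a constant skew-Hermitian matrix. This term contributes zero.

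*Viscosity.* Both $Z_iu$ and $Z_i^2u$ vanish on $\partial D$, and the commutator of $\nabla$ with $Z_i$ is a constant-coefficient first-order operator. Hence
$$\operatorname{Re}\langle\Delta u,Z_iZ_iu\rangle\ge G^2-C(XG+X^2).$$
Integration by parts also gives
$$\operatorname{Re}\langle\Delta u,\operatorname{div}(a\Gamma\nabla u)\rangle=\int a\,\Gamma^{ij}\partial_i\partial_ku\cdot\partial_j\partial_k\bar u-\frac12\int\Delta a\,\Gamma^{ij}\partial_iu\cdot\partial_j\bar u .$$
The right side is at least $c\int a|\nabla^2u|^2-C\delta^{-1}X^2$.

*Pressure.* By the second formula in (5.1), $Lu$ is divergence-free. By the first, on $\partial D$ we have $Lu=2Eu=2(x\cdot\nu)\partial_\nu u$, where $\nu$ is the unit normal. This vector is tangential, because $u|_{\partial D}=0$ and $\operatorname{div}u=0$. So $\langle\nabla p,Lu\rangle=0$.

Since $b|_{\partial D}=0$ and $\operatorname{div}u=0$, two integrations by parts give
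$$\langle\nabla p,L_\delta u\rangle=\int\Gamma^{ij}\,\partial_ip\;\partial_kb\;\partial_j\bar u_k .$$
The vector $\nabla b$ is bounded, supported in $D_{C\delta}$, and normal to the level sets of $\rho$. On these level sets, incompressibility expresses $\nu\cdot\partial_\nu u$ through tangential derivatives. Hence $|\partial_kb\,\partial_ju_k|\lesssim\sum_i|Z_iu|$.

By (2.4), $\|Z_iu\|_{L^2(D_{C\delta})}\lesssim\delta G$. By (6.3), (2.4) and (6.1),
$$\|\nabla p\|_{L^2(D_{C\delta})}\lesssim\Omega\delta X+X/h+\delta^{1/2}m\lesssim\delta h^{-2}X .$$
The pressure term is therefore $O(\delta^2h^{-2}XG)=O(h^{-2/5}XG)$.

*Source.* By the symmetry of $L$ and (2.1),
$$\operatorname{Re}\langle\varphi,Lu\rangle=n(n+3)\|\nabla u\|^2\lesssim h^{-4/5}X^2 .$$
Also $|\langle\varphi,\operatorname{div}(b\Gamma\nabla u)\rangle|\lesssim\delta mX\lesssim h^{-7/10}X^2$, by (6.1).

Altogether,
$$G^2+\int a|\nabla^2u|^2\lesssim h^{-2/5}XG+h^{-4/5}X^2 .$$
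Young's inequality finishes the proof. ∎

**Lemma 10.** If $n\le h^{-2/5}$ and $|1-\lambda|\ge\varepsilon$, where $0<\varepsilon\le1$, then
$$\|u\|_4\lesssim\varepsilon^{-1/2}h^{1/4+1/120}X .$$

*Proof.* We work in the coordinates $y$, in which all norms are equivalent to the original ones. Put $X_1=\varepsilon^{-1/2}X$. Lemma 8 gives
$$\|u\|\lesssim[u]\lesssim h^{1/2}X_1 .$$
Now use Lemma 9, the inequality $\|Z_iu\|^2\le\|u\|\|Z_i^2u\|$, and interpolation on $\{|y|<3/4\}$. We obtain
$$\sum_i\|Z_iu\|+\|\nabla u\|_{L^2(|y|<3/4)}\lesssim h^{1/20}X_1.\tag{6.4}$$
Let $(r,\vartheta)$ be horizontal polar coordinates, so that $Z_3=\partial_\vartheta$. Put $r_0=h^{1/60}$.

*Away from the axis.* For $v\in H^1(\mathbb R^2)$ with compact support, the fundamental theorem of calculus gives
$$\int\sup_r\big(r|v|^2\big)\,d\vartheta\le2\|v\|\|\nabla'v\|,\qquad
\int_{r_0}^\infty\sup_\vartheta|v|^2\,dr\lesssim r_0^{-1}\|v\|\big(\|v\|+\|\partial_\vartheta v\|\big).$$
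The product of the two left sides bounds $\int_{r>r_0}|v|^4$. Apply this on each horizontal plane and integrate in $y_3$:
$$\int_{r>r_0}|u|^4\lesssim r_0^{-1}[u]^2\|\nabla u\|\big(\|u\|+\|Z_3u\|\big)\lesssim h^{1+1/30}X_1^4 .$$

*Near the axis.* If $r\le2r_0$ and $|y|\ge3/4$, then $|y_3|\ge1/2$. The identities $y_3\partial_1=Z_2+y_1\partial_3$ and $y_3\partial_2=-Z_1+y_2\partial_3$ then give
$$|\nabla'u|\lesssim\sum_i|Z_iu|+r_0|\nabla u| .$$
With $\chi$ as in Lemma 9, (6.4) implies
$$\|\nabla'(\chi(r/r_0)u)\|\lesssim\big(h^{1/20}+r_0+h^{1/2}/r_0\big)X_1\lesssim h^{1/60}X_1 .$$
By (2.3), $\int_{r<r_0}|u|^4\lesssim h^{1+1/30}X_1^4$. Adding the two regions proves the lemma. ∎

## 7. Proof of Theorem 1

**High time frequencies.** The $L^4$ Stokes resolvent estimate [9] states that a solution $v\in V$ of $i\tau v-\Delta v+\nabla p=F\in L^4(D)$ satisfies $|\tau|\|v\|_4\le C_D\|F\|_4$. Apply it with $v=R(\tau)u_0$ and $F=u_0-\Omega Jv$. With $C_0=\max(2,2C_D)$, we get
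$$\|R(\tau)u_0\|_4\lesssim\|u_0\|_4/\tau\qquad(\tau\ge C_0\Omega).\tag{7.1}$$

**One mode.** For every mode, Lemma 8 gives
$$\|R(\tau)\varphi\|_{L^{q'}(I;L^4)}\lesssim n^2h^{-1/4}\ell.\tag{7.2}$$

Now suppose $n<h^{-1/3000}$, and take $\varepsilon=h^{1/120}$. For large $\Omega$, Lemma 7(b) gives $1-|\lambda_*|\ge ch^{1/250}\ge2\sqrt\varepsilon$. On the window $I_0=\{\tau:|1-\lambda|<\varepsilon\}$ we thus have $|\tau-\tau_*|\ge\sqrt\varepsilon\,\Omega$. By Lemma 8 and $\varepsilon\Omega\ge1$,
$$\|R(\tau)\varphi\|_{L^{q'}(I_0;L^4)}\lesssim n^2h^{-1/4}\ell\,\frac{(\varepsilon\Omega)^{1/q'}}{\sqrt\varepsilon\,\Omega}\le n^2h^{-1/4}\ell\sqrt\varepsilon .$$
On $I\setminus I_0$ we use Lemma 10 and the $L^{q'}$ bound for $X$. Together these give
$$\|R(\tau)\varphi\|_{L^{q'}(I;L^4)}\lesssim n^2h^{-1/4+1/240}\ell\qquad(n<h^{-1/3000}).\tag{7.3}$$

**Summation.** For each $\tau$, the series $R(\tau)u_0=\sum_jc_jR(\tau)\varphi_j$ converges in $V$. By (7.2), (7.3) and (5.2),
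$$\|R(\tau)u_0\|_{L^{q'}(I;L^4)}\lesssim h^{-1/4}\ell\,\big(h^{1/240}+h^{(s-7/2)/3000}\big)\|u_0\|_{H^s}.$$
Fix $\sigma>0$ with
$$6\sigma<\min\Big(\frac1{240},\ \frac{s-7/2}{3000}\Big).$$
This choice does not depend on $q$. The range $\tau\ge C_0\Omega$ is covered by (7.1). Negative $\tau$ are covered by conjugation, since $u_0$ is real. Hence, for every $q>8$,
$$\|R(\tau)u_0\|_{L^{q'}(\mathbb R;L^4)}\lesssim\Omega^{1/8-3\sigma}\|u_0\|_{H^s}.$$

**Conclusion.** Combining this with (4.1) and the hypotheses of the theorem,
$$\|U\|_{\mathcal Y}\lesssim\Omega^{1/8-2\sigma}+\Omega^{-1/8+\alpha}\ell .$$
Choose $q>8$ with $1/q<\min(\sigma,\,1/4-\alpha)$. For $\Omega\ge\Omega_0(D,s,\alpha)$ we then have $\|U\|_{\mathcal Y}\le c\,\Omega^{1/8-1/q}/\ell$. By Proposition 6, (NS) is globally regular. ∎
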